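\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,times}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\DeclareMathOperator{\av}{av}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tO}{\tilde O}
\newcommand{\cst}{\mathrm{const}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Analysis of the Steger--Wormald algorithm for sparse and dense regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random regular graphs, diminishing urn models, generating functions}

\begin{document}

\begin{abstract}
The algorithm of Steger and Wormald builds a $d$-regular graph on $n$ vertices by joining random pairs of free half-edges, avoiding loops and multiple edges. Its output was known to be asymptotically uniform for $d\le n^{1/2-\varepsilon}$. We prove that this holds, in total variation, for all $d\le(1-\varepsilon)n$, and we find the limiting probability of getting stuck as an explicit series in $d/n$. Consequently, asymptotically uniform regular graphs of any degree can be generated in linear expected time. The proof treats the algorithm as a diminishing urn and solves a normalized form of its recurrence.
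\end{abstract}

\maketitle

\begin{quote}\footnotesize
Nous montrons que l'algorithme de Steger et Wormald engendre un graphe $d$-r\'egulier asymptotiquement uniforme pour tout $d\le(1-\varepsilon)n$, et nous calculons sa probabilit\'e limite de succ\`es.
\end{quote}

\section{Introduction}

\subsection{The Steger--Wormald urn}

An urn contains $d\ge1$ balls of each of $n$ colors, where $dn=2m$ is even. The colors are the vertices of a graph that initially has no edges. Two balls are drawn at random. If their colors $u,v$ are distinct and not yet adjacent, the balls are discarded and the edge $uv$ is added. Otherwise they are put back. This is the algorithm of Steger and Wormald \cite{SW}.

If the current graph is $G$, then $r_u=d-\deg_Gu$ balls of color $u$ are left, and the next edge is $uv\notin G$ with probability
\[
 \frac{r_ru_v}{Z(G)}\Big|_{\,r_ru_v:=r_ur_v},\qquad
 Z(G):=\sum_{uv\notin G}r_ur_v ,
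\]
that is, with probability proportional to $r_ur_v$. The sum is over unordered pairs of distinct vertices. The graphs with $Z(G)=0$ are absorbing. We say that the algorithm \emph{succeeds} if it empties the urn, in which case it has built a $d$-regular graph. There are two basic questions: (i) how likely is success? and (ii) for which $d$ is the result close to uniform?

We answer both for all $d\le(1-\varepsilon)n$. The probability of success is $\theta(d/n)+o(1)$, where
\begin{equation}\label{theta}
 \theta(\lambda)=\sum_{j\ge0}\frac{(-1)^j}{4^j}\,\frac{4j-1}{2j-1}\binom{2j}{j}\lambda^{j(2j-1)}
 =1-\frac32\lambda+\frac78\lambda^6-\frac{11}{16}\lambda^{15}+\cdots .
\end{equation}
Given success, the total variation distance from the uniform distribution tends to zero (Theorem~\ref{main}). Taking complements for $d>n/2$ gives a linear-time generator for every degree (Theorem~\ref{time}).

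\subsection{Earlier work}\label{earlier}

\step{\emph{The algorithm.}}
Steger and Wormald \cite{SW} proved that for $d=o(n^{1/28})$ the algorithm succeeds with probability $1-o(1)$ and produces every $d$-regular graph with $1+o(1)$ times the uniform probability. Kim and Vu \cite{KV} extended the range to $d\le n^{1/3-\varepsilon}$. Bayati, Kim and Saberi \cite{BKS} obtained uniformity in total variation for $d\le n^{1/2-\varepsilon}$. To our knowledge, both questions were open beyond this range. These proofs fix the final graph and average the product of the factors $1/Z$ over a uniformly random order of its edges.

\step{\emph{Other generators.}}
Switching algorithms give exactly uniform samples in expected polynomial time for $d=O(n^{1/3})$ \cite{MW} and for $d=o(\sqrt n)$ \cite{GW,AGW}. Markov chains cover all $d$ with any prescribed accuracy \cite{JS,CDG}, but the time bounds in those papers are polynomials of high degree.

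\step{\emph{The $d$-process.}}
The weights $r_ur_v$ matter. If all admissible pairs of vertices are equally likely, the final graph is asymptotically singular to the uniform one for every fixed $d\ge31$, as Harangi and M\'arton \cite{HM} have shown. See \cite{MSW} for irregular degrees.

\subsection{Recurrence}

Let $P_t(G)$ be the probability that the algorithm visits a given graph $G$ with $t$ edges and maximum degree at most $d$. Distinguishing the last edge added, we get
\begin{equation}\label{rec}
 P_t(G)=\sum_{uv\in G}\frac{(r_u+1)(r_v+1)}{Z(G-uv)}\,P_{t-1}(G-uv).
\end{equation}
Hwang, Kuba and Panholzer \cite{HKP} solve recurrences for diminishing urns by inserting a combinatorial normalizing factor. The factor removes the boundary terms and leaves a first-order equation, which they reduce to ordinary differential equations. Our recurrence admits a similar normalization. On non-absorbing states, the substitution $P_t(G)=Z(G)h_t(G)/\prod_ur_u!$ turns \eqref{rec} into
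\begin{equation}\label{norm}
 Z(G)\,h_t(G)=\sum_{e\in G}h_{t-1}(G-e).
\end{equation}
The right side no longer involves the degree bound. It describes sampling without replacement from the edges of $G$.

In Section~\ref{bulk} we solve \eqref{norm} approximately, by reducing it to a first-order system in three unknowns. Checking an explicit approximate solution against a recurrence is in the spirit of Yau \cite{Yau} and of Liebenau and Wormald \cite{LW}. The approximation breaks down in the last few steps. These form a simpler urn, which we solve exactly in Section~\ref{urn} with a binomially normalized generating function, as in \cite{HKP}. Section~\ref{last} joins the two parts.

Throughout, $\varepsilon>0$ is fixed, $n$ is large, and
\[
 \ell=\log n,\qquad K=\lceil\exp(\ell^{1/3})\rceil .
\]
Thus $K$ exceeds every fixed power of $\ell$, and $K=n^{o(1)}$. We write $X\prec X'$ or $X=\tO(X')$ if $|X|\le\ell^{C}X'$ for a constant $C$. The letter $\delta$ denotes a positive constant that may decrease from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-C})$ for every $C$. All estimates are uniform in $d$ and $t$.

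\section{The greedy matching urn}\label{urn}

Suppose that $2k$ balls are left, all of different colors. Call a pair of these colors \emph{admissible} if it is not yet an edge. The algorithm now repeatedly chooses a uniform admissible pair and deletes its two vertices.

Put $N_k=k(2k-1)$. Let $h_{k,i}$ be the probability of success when the admissible pairs form a uniform $i$-subset of all $N_k$ pairs. The chosen pair meets $4k-4$ others, and the surviving admissible pairs are again uniform given their number (cf.\ \cite{DFP}). Hence, for $k,i\ge1$,
\[
 h_{k,i}=\sum_l\frac{\binom{N_{k-1}}{l}\binom{4k-4}{i-1-l}}{\binom{N_k-1}{i-1}}\,h_{k-1,l},
 \qquad h_{k,0}=0,\quad h_{0,0}=1 .
\]
The normalized generating function $H_k(z):=\sum_i\binom{N_k}{i}h_{k,i}z^i$ therefore satisfies
\[
 H_k'(z)=N_k(1+z)^{4k-4}H_{k-1}(z),\qquad H_k(0)=0\quad(k\ge1),\qquad H_0=1 .
\]
If each pair is inadmissible independently with probability $\lambda$, the probability of success is $\theta_k(\lambda):=\lambda^{N_k}H_k(1/\lambda-1)$. In the variable $s=\log(1/\lambda)$ the equation becomes $d\theta_k/ds=N_k(\theta_{k-1}-\theta_k)$. Its solution is
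\begin{equation}\label{expsum}
 \theta_k(e^{-s})=\PP\Big\{\sum_{j=1}^kE_j/N_j\le s\Big\},
\end{equation}
with independent standard exponential variables $E_j$. Partial fractions and the identity $N_i-N_j=(i-j)(2i+2j-1)$ give
\begin{equation}\label{thetak}
 \theta_k(\lambda)=1-\sum_{j=1}^k\lambda^{N_j}\prod_{\substack{i\le k\\ i\ne j}}\frac{N_i}{N_i-N_j}
 =\sum_{j=0}^k\frac{(-1)^j}{4^j}\frac{4j-1}{2j-1}\binom{2j}{j}\lambda^{N_j}\prod_{i=1}^j\frac{2k-2i+2}{2k+2i-1}.
\end{equation}
The last product lies in $[0,1]$ and tends to $1$ for fixed $j$. So $\theta_k\to\theta$ uniformly on $[0,1-\varepsilon]$. The series $\sum_{j\ge1}E_j/N_j$ has finite mean and is smaller than any given $s>0$ with positive probability. By \eqref{expsum}, $\theta$ is thus positive and nonincreasing on $[0,1)$.

We also need an estimate for the number $Z_j$ of admissible pairs when $2j$ vertices remain. We use the standard exponential representation. Give all pairs independent standard exponential weights, call those of weight at most $s$ admissible, and always choose the lightest remaining pair. Let $s_j$ be the last weight chosen when $2j$ vertices remain, with $s_k=0$. Then $\E s_j\le\sum_{i>j}1/N_i\le1/j$. Given the choices so far, $Z_j$ is binomial with parameters $N_j$ and $(1-\lambda e^{s_j})^+$. Since $\min(1,e^y-1)\le2y$ for $y\ge0$, it follows that
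\[
 \E|Z_j-(1-\lambda)N_j|=O(j).
\]
For $z\ge1$ and $B>0$ we have $\log^+(B/z)\le(2+2\log^+B)|z-B|/B$, as one sees by treating $z\ge B/2$ and $z<B/2$ separately. Taking $B=(1-\lambda)N_j$ and summing over $j$ completes the proof of the following.

\begin{theorem}\label{greedy}
Suppose that each pair among $2k\ge4$ vertices is inadmissible independently with probability $\lambda\le1-\varepsilon$. The probability of success is given by \eqref{thetak}. It is bounded away from zero and converges to $\theta(\lambda)$ uniformly in $\lambda$. Moreover,
\begin{equation}\label{logs}
 \E\Big(\sum_{j=1}^k\log^+\frac{(1-\lambda)N_j}{Z_j}\;\Big|\;\text{success}\Big)=O(\log^2k).
\end{equation}
\end{theorem}

\section{An approximate solution of the recurrence}\label{bulk}

In this section $n^{1/30}\le d\le(1-\varepsilon)n$ and $0\le t\le m-K$. We put
\[
 k=m-t,\quad \tau=\frac tm,\quad x=\frac{2t}n,\quad \rho=\frac{2k}n,\quad q=\frac xn,\quad \sigma^2=1+\min(x,\rho).
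\]
Since $K\le k\le n^2$, both $\tO(k^{-\delta})$ and $\tO(d^{-\delta})$ may be replaced by $O(k^{-\delta})$, with a smaller $\delta$. We write ``$\cst$'' for quantities that depend only on $n,d,t$.

\subsection{A first-order system}

Let $G$ have $t$ edges and adjacency matrix $A$. Define
\[
 \eta_u=\deg u-x=\rho-r_u,\quad \zeta=A\eta,\quad
 U=\sum_u\eta_u^2,\quad V=\sum_u\eta_u^3,\quad T=\sum_{uv\in G}\eta_u\eta_v .
\]
Write $\mean f=\frac1n\sum_uf_u$. Then $\mean\eta=0$, $\mean\zeta=\mean{\eta^2}=U/n$ and $\sum_u\eta_u\zeta_u=2T$. We have
\begin{equation}\label{rr}
 \sum_{u<v}r_ur_v=\binom n2\rho^2-\frac U2,\qquad \sum_{uv\in G}r_ur_v=t\rho^2-\rho U+T .
\end{equation}
Subtracting gives
\begin{equation}\label{Z}
 Z=Z_0(1+y),\qquad Z_0:=\rho^2\Big(\binom n2-t\Big)\asymp k^2,\qquad y:=\frac{(\rho-\frac12)U-T}{Z_0}.
\end{equation}

We look for a solution of \eqref{norm} proportional to $e^{\Phi_t}$, where $\Phi_t=a_tU+b_tT+c_tV$. Deleting an edge $e=uv$ lowers $\eta_u$ and $\eta_v$ by one and then adds $2/n$ to all coordinates. With $p=\eta_u+\eta_v$, this gives
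\begin{align*}
 U(G-e)&=U-2p+\cst,\\
 T(G-e)&=T-\eta_u\eta_v-(\zeta_u+\zeta_v-2U/n)+(1-4/n)p+\cst,\\
 V(G-e)&=V-3(\eta_u^2+\eta_v^2-2U/n)+3(1-4/n)p+\cst .
\end{align*}
Abbreviate $(a,b,c)=(a_{t-1},b_{t-1},c_{t-1})$. Then
\begin{equation}\label{del}
 \Phi_{t-1}(G-e)=aU+bT+cV+gp-\xi+\cst,
\end{equation}
where
\begin{gather*}
 g=-2a+(1-4/n)(b+3c),\qquad \xi=b\eta_u\eta_v+\omega_u+\omega_v,\\
 \omega_u=b(\zeta_u-U/n)+3c(\eta_u^2-U/n).
\end{gather*}
Let $\av$ denote the average over the edges $uv$ of $G$, taken in both orientations. From $\deg u=x+\eta_u$ and $\mean\omega=0$ we obtain
\begin{gather*}
 t\av p=U,\qquad t\av p^2=xU+V+2T,\qquad t\av p^3=xV+n\mean{\eta^4+3\eta^2\zeta},\\
 t\av\xi=3bT+3cV,\qquad t\av(p\xi)=x(2bT+3cV)+n\mean{b\eta^2\zeta+(\eta^2+\zeta)\omega}.
\end{gather*}
Consequently,
\begin{equation}\label{LR}
 \av\big(gp+\tfrac12g^2p^2+\tfrac16g^3p^3-\xi-gp\xi\big)=L+R_1,
\end{equation}
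with
\begin{align*}
 L&=\Big(\frac gt+\frac{g^2}n\Big)U+\Big(\frac{g^2-3b}t-\frac{4gb}n\Big)T
   +\Big(\frac{g^2/2-3c}t+\frac{g^3/3-6gc}n\Big)V,\\
 R_1&=\frac{gn}t\Big(\frac{g^2}6\mean{\eta^4+3\eta^2\zeta}-\mean{b\eta^2\zeta+(\eta^2+\zeta)\omega}\Big).
\end{align*}
We shall see that $\mean{\zeta^2}$ contributes one more linear term $\gamma U$, where $\gamma:=q(1-q)(b^2-gbn/t)$. So we start from $a_0=b_0=c_0=0$ and define $a_t,b_t,c_t$ by comparing the coefficients of $U,T,V$ in
\begin{equation}\label{system}
 (a_t-a)U+(b_t-b)T+(c_t-c)V=L+\gamma U-y .
\end{equation}

We claim that
\begin{equation}\label{coef}
 |a_t|\le\tau\Big(\frac{\ell^2}n+\frac{\ell^{15}}k\Big),\qquad a_t\le\frac{\ell^{15}}k,\qquad |b_t|,|c_t|\le\frac{\ell^7\tau}k .
\end{equation}
Assume this up to time $t-1$. Then $g\ge-3\ell^{15}/k$ and $|g|\le3\tau(\ell^2/n+\ell^{15}/k)$. Using $k\le m\le n^2$ and $n/m\le2n^{-1/30}$, we get
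\begin{equation}\label{gb}
 g\prec\frac{\tau}{\sqrt k},\qquad \frac{gn}t=O\Big(\frac{\ell^2}k\Big),\qquad
 \frac{g^2}t+\frac{|g|^3}n=O\Big(\frac{\ell^6}{k^2}\Big),\qquad \gamma=O\Big(\frac{\ell^{14}}{k^2}\Big).
\end{equation}
Since $g+2a=O(\ell^7\tau/k)$, the system \eqref{system} reads
\begin{align*}
 a_t&=(1-2/t-2g/n)\,a-\rho/Z_0+O(\ell^{14}k^{-2}),\\
 b_t&=(1-3/t-4g/n)\,b+1/Z_0+g^2/t,\\
 c_t&=(1-3/t-6g/n)\,c+O(\ell^6k^{-2}).
\end{align*}
The three multipliers are $O(1)$ for $t\le3$ and lie in $[0,1+18\ell^{15}/(nk)]$ for $t\ge4$. Any product of consecutive multipliers is therefore $O(1)$. Also $\rho/Z_0=O(1/(nk))$, and
\[
 \sum_{i=1}^t(m-i)^{-2}\le\frac{2\tau}k,\qquad \sum_{i=1}^t(m-i)^{-1}=O(\ell\tau).
\]
Iterating the three equations now gives the bounds on $|a_t|,|b_t|,|c_t|$. For the upper bound on $a_t$, drop the negative terms $-\rho/Z_0$ from time $4$ on. This proves \eqref{coef}. Finally, the terms $g^2/t$ have sum $\tO(1/m)$ over all times, so the second equation also gives
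\begin{equation}\label{bK}
 b_{m-K}=O(1/K).
\end{equation}

\subsection{Resampling two vertices}\label{trade}

Let $\Omega_t$ be the set of graphs with $t$ edges, maximum degree at most $d$, and $\|\eta\|_\infty\le\ell^3\sigma$. Our candidate for $P_t$ is the probability measure
\[
 \mu_t(G)\propto e^{\Phi_t(G)}\Big/\prod_ur_u!\qquad(G\in\Omega_t).
\]
In this subsection $G$ has law $\mu_t$. On $\Omega_t$ we have
\[
 \sigma^2\le3\sqrt k,\qquad \sum_u|\eta_u|\le4k,\qquad U\le4\ell^6k .
\]
For the last bound, use $U\le n\|\eta\|_\infty^2$ if $\min(x,\rho)\ge1$, and $U\le4k\|\eta\|_\infty$ otherwise. We shall work with the rescaled vectors
\[
 \alpha=k^{-1/4}\eta,\qquad \beta=k^{-1/2}\zeta .
\]
Call $t$ \emph{central} if $\sigma>k^{1/5}$. In that case $2k/n\ge k^{2/5}/2$, and hence $x,\rho\ge n^{2/3}/6$.

\step{The conditional law.}
We use the resampling step known as a curveball trade \cite{CBS}. Fix $u\ne v$. Let $\mathcal F$ be generated by $G-u-v$, by $A_{uv}$, and by the sums $A_{uw}+A_{vw}$ for $w\ne u,v$. Let $D$ be the set of those $w$ for which this sum is $1$. Given $\mathcal F$, the graph is determined by the signs $\chi_w=A_{uw}-A_{vw}$, $w\in D$. Put
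\[
 j=\sum_{w\in D}\chi_w=\eta_u-\eta_v,\qquad Y=\sum_{w\in D}\chi_w\eta_w .
\]
The quantities $p=\eta_u+\eta_v$ and $s=r_u+r_v$ are $\mathcal F$-measurable. A sign vector has conditional probability proportional to
\[
 \mathbf 1\{|p|+|j|\le2\ell^3\sigma\}\binom{s}{(s+j)/2}
 \exp\Big(\frac{a_t}2j^2+\frac{3c_t}4pj^2-\frac{b_t}4A_{uv}j^2+\frac{b_t}2jY\Big).
\]

Let $\mathcal F^+$ be generated by $\mathcal F$ and $j$; it determines all degrees. Let $\E_0$ refer to the uniform law on sign vectors with sum $j$. For all real $f_w$,
\begin{equation}\label{subg}
 \E_0\exp\Big(\sum_Df_w(\chi_w-\E_0\chi_w)\Big)\le\exp\Big(\sum_Df_w^2\Big),\qquad \E_0\chi_w=\frac j{|D|}.
\end{equation}
Indeed, the signs are negatively associated \cite{JP}. For $f$ of one sign, Hoeffding's lemma thus gives the bound $\exp(\frac12\sum f_w^2)$, and the Cauchy--Schwarz inequality gives the general case.

We have $\E_0Y\prec\sigma^2$, and by \eqref{coef} both $b_tj\,\E_0Y$ and $b_tj\sqrt U$ are $\tO(k^{-1/4})$. By \eqref{subg} and Jensen's inequality, $\E_0e^{b_tjY/2}=1+\tO(k^{-1/4})$. For the same reason, the density $\varphi$ of the signs given $\mathcal F^+$, relative to the uniform law, satisfies
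\begin{equation}\label{dens}
 \big(\E_0(\varphi-1)^2\big)^{1/2}\prec k^{-1/4}.
\end{equation}
With $a_t^-=\max(-a_t,0)$, the law of $j$ given $\mathcal F$ is therefore proportional to
\begin{equation}\label{lawj}
 \big(1+\tO(k^{-1/4})\big)\,\mathbf 1\{|p|+|j|\le2\ell^3\sigma\}
 \binom{s}{(s+j)/2}\binom{|D|}{(|D|+j)/2}e^{-a_t^-j^2/2}.
\end{equation}

\step{Degrees.}
Apart from the first, all factors in \eqref{lawj} are nonincreasing functions of $|j|$. So the tails of $|j|$ are at most twice those of a sum of $\min(s,|D|)\le4\ell^3\sigma^2$ independent fair signs. Since $\mean\eta=0$, a union bound over $u,v$ gives
\begin{equation}\label{supeta}
 \|\eta\|_\infty\le\ell^{5/2}\sigma\qquad\text{w.o.p.}
\end{equation}

\step{Sums over neighborhoods.}
In this step and the next we condition on an arbitrary degree sequence occurring in $\Omega_t$. If the restriction of a vector $f$ to $D$ is $\mathcal F^+$-measurable, then \eqref{subg} and \eqref{dens} give, w.o.p.,
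\begin{equation}\label{diff}
 |(Af)_u-(Af)_v|\le(|j|+2)\|f\|_\infty+\ell\Big(\sum_Df_w^2\Big)^{1/2}.
\end{equation}
Taking $f=\eta$ and averaging over $v$, we find
\begin{equation}\label{supzeta}
 \|\zeta\|_\infty\le\ell^7\sqrt k\qquad\text{w.o.p.}
\end{equation}

Suppose that $x>\sqrt d$, so that $|D|=O(x)$ and $\sigma=O(\sqrt x)$. Average \eqref{diff} over $v$ and use $\mean{Af}=x\mean f+\mean{\eta f}$. This gives, w.o.p.\ for all $u$,
\begin{equation}\label{mix}
 (Af)_u=x\big(\mean f+O(k^{-\delta})\big)\qquad\text{for }f\in\{1,\alpha,\alpha^2,\beta\}.
\end{equation}
In the case $f=\beta$ we first replace $\zeta_w$ by the $\mathcal F^+$-measurable quantity $\zeta_w-A_{uw}\eta_u-A_{vw}\eta_v$. This changes $\beta_w$ by $\tO(k^{-1/4})$.

Now let $x$ be arbitrary and let $f$ be determined by the degrees. The next three estimates hold w.o.p.\ with error $\tO(\sigma\|f\|_\infty+\|f\|_2)$. Averaging \eqref{diff} gives $(Af)_u\approx q\sum_wf_w$. Put $C_{uv}=\sum_wA_{uw}A_{vw}f_w$. For $u'\ne u,v$, applying \eqref{diff} to the pair $u,u'$ and the vector $(A_{vw}f_w)_w$ gives $C_{uv}\approx C_{u'v}$. Averaging over $u'$ gives $C_{uv}\approx q(Af)_v$. Since $\sum_Df_w=(Af)_u+(Af)_v-2C_{uv}+O(\|f\|_\infty)$, the choices $f=1,\eta,\eta^2$ yield, w.o.p.,
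\begin{equation}\label{D}
 |D|=2x(1-q)+\tO(\sqrt n),\quad \sum_D\eta_w\prec\sqrt k,\quad \sum_D\eta_w^2=2q(1-q)U+\tO(k^{3/4}).
\end{equation}

\step{Averages involving $\beta$.}
Assume \eqref{D}. Then $\E_0Y=j\sum_D\eta_w/|D|$ is $\tO(\sqrt{k/x})$ if $t$ is central, and $\tO(\sigma^2)=\tO(k^{2/5})$ otherwise. For $w\ne w'$ we have $\E_0\chi_w\chi_{w'}=(j^2-|D|)/(|D|(|D|-1))$. Since $|j|\le|D|$, this gives
\[
 \E_0Y^2-\sum_D\eta_w^2\prec(\E_0Y)^2+\sigma\Big|\sum_D\eta_w\Big|+\sigma^3=O(k^{1-\delta}).
\]
Put
\[
 X_{uv}=\beta_u-\beta_v=\frac{Y-A_{uv}j}{\sqrt k},\qquad X'_{uv}=X_{uv}^2-\frac{2q(1-q)U}k .
\]
By \eqref{subg}, $\E_0X_{uv}^4\prec1$. So \eqref{dens} shows that w.o.p.\ both $\E(X_{uv}\mid\mathcal F^+)$ and $\E(X'_{uv}\mid\mathcal F^+)$ are $O(k^{-\delta})$.

If $u,v,u',v'$ are distinct, then w.o.p.\ $X_{u'v'}$ and $X'_{u'v'}$ are within $\tO(k^{-1/4})$ of $\mathcal F^+$-measurable variables of size $\tO(1)$. All these variables are bounded by a power of $n$, so the exceptional events are negligible. Hence
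\[
 \E X_{uv}X_{u'v'}=O(k^{-\delta}),\qquad \E X'_{uv}X'_{u'v'}=O(k^{-\delta}).
\]
Let $\bar\beta_u=\beta_u-\mean\beta=\frac1n\sum_vX_{uv}$, and note that $\mean\beta=\mean{\alpha^2}$. The first estimate gives $\E\bar\beta_u\bar\beta_{u'}=O(k^{-\delta})$ for $u\ne u'$. Thus $\E\mean{\alpha^2\bar\beta}^2=O(k^{-\delta})$, and from $2T=\sqrt k\sum_u\eta_u\bar\beta_u$ we get
\[
 \E T^2\prec kU+k^{1-\delta}\Big(\sum_u|\eta_u|\Big)^2\prec k^{3-\delta}.
\]
The second estimate applies in the same way to $\mean{\bar\beta^2}=\frac1{2n^2}\sum_{u,v}X_{uv}^2$.

We now remove the conditioning on the degrees, and write $F\simeq F'$ if $\E|F-F'|=O(k^{-\delta})$ under $\mu_t$. We have proved
\begin{equation}\label{llnb}
 \mean{\alpha^2\beta}\simeq\mean{\alpha^2}^2,\qquad
 \mean{\beta^2}\simeq\mean{\alpha^2}^2+\frac{q(1-q)U}k,\qquad k^{-3/2}T\simeq0 .
\end{equation}

\step{Averages involving only $\alpha$.}
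We show that there is a deterministic $\kappa=O(1)$ such that
\begin{equation}\label{llna}
 \mean{\alpha^2}\simeq\kappa,\qquad \mean{\alpha^4}\simeq3\kappa^2 .
\end{equation}
If $t$ is not central, then $\|\alpha\|_\infty\prec k^{-1/20}$ and we take $\kappa=0$. If $t$ is central, define $W$ by
\[
 \frac1W=\frac1{2\rho}+\frac1{2x(1-q)}+a_t^- ,
\]
so that $\sigma^2\prec W\le2\sigma^2$. By \eqref{supeta} and \eqref{D}, w.o.p.\ the indicator in \eqref{lawj} allows all $|j|\le\ell^3\sigma$, and $s$ and $|D|$ equal $2\rho$ and $2x(1-q)$ up to factors $1+\tO(n^{-1/6})$. By Stirling's formula, \eqref{lawj} is then proportional to $(1+O(k^{-\delta}))e^{-j^2/(2W)}$ on the allowed integers of one parity. Comparing sums with integrals, we get w.o.p.
\[
 \E(j^2\mid\mathcal F)=W\big(1+O(k^{-\delta})\big),\qquad \E(j^4\mid\mathcal F)=3W^2\big(1+O(k^{-\delta})\big).
\]
For a pair $u',v'$ disjoint from $u,v$, the difference $\eta_{u'}-\eta_{v'}$ is $\mathcal F$-measurable. So the second moment argument above applies to the averages of $(\alpha_u-\alpha_v)^2$ and $(\alpha_u-\alpha_v)^4$ over all $u,v$. These averages are $2\mean{\alpha^2}$ and $2\mean{\alpha^4}+6\mean{\alpha^2}^2$. This gives \eqref{llna} with $\kappa=W/(2\sqrt k)$.

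\subsection{The error in one step}

Let $\Gamma_t\subseteq\Omega_t$ consist of the graphs that satisfy the inequalities \eqref{supeta} and \eqref{supzeta} with their right sides doubled. On $\Gamma_t$ we have
\begin{equation}\label{sizes}
 \alpha_u,\beta_u\prec1,\qquad |T|+|V|\prec\sqrt k\min(k,n\sigma),\qquad y\prec k^{-1/2}.
\end{equation}
Let $\nu_t$ be the probability measure proportional to $Z\mu_t$. We always have $Z\le2k^2$, and $\Gamma_t$ holds w.o.p. By \eqref{Z}, it follows that $\nu_t=O(\mu_t)$ and $\|\nu_t-\mu_t\|_1\prec k^{-1/2}$.

Let $\Pi$ be the transition kernel of the algorithm, taken to be zero on absorbing states. We compare the probability measures $\nu_{t-1}\Pi$ and $\nu_t$. Adding an edge changes each $\eta_w$ by $O(1)$ and each $\zeta_w$ by at most $\|\eta\|_\infty+O(1)$. So $\Gamma_t$ holds w.o.p.\ under both measures. If $G\in\Gamma_t$, then $G-e\in\Omega_{t-1}$ for all $e\in G$. The cancellation that led to \eqref{norm}, together with \eqref{del} and \eqref{system}, then gives
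\begin{equation}\label{ratio}
 \log\frac{(\nu_{t-1}\Pi)(G)}{\nu_t(G)}=\cst+\log\av e^{gp-\xi}-\log(1+y)-L-\gamma U+y .
\end{equation}

By \eqref{coef} and \eqref{gb}, we have $gp\prec k^{-1/4}$ and $\xi\prec k^{-1/2}$ on $\Gamma_t$. Taylor's formula and \eqref{LR} give
\[
 \av e^{gp-\xi}=1+L+R_1+R_2+\tO(k^{-5/4}),\qquad
 R_2:=\av\Big(\frac{g^4p^4}{24}-\frac{g^2p^2\xi}2+\frac{\xi^2}2\Big).
\]
Here $R_1,R_2\prec1/k$. In $L$, the terms $bT/t$ and $cV/t$ are $\tO(n\sigma/(m\sqrt k))=\tO((dk)^{-1/2})$ by \eqref{sizes}. The other terms containing $T$ or $V$ are $\tO(k^{-3/4})$ by \eqref{gb}. Hence
\begin{equation}\label{Lsize}
 \sqrt k\,L=B\mean{\alpha^2}+O(k^{-\delta}),\qquad B:=k(gn/t+g^2)\prec1 .
\end{equation}
Expanding both logarithms, we see that \eqref{ratio} equals
\[
 \cst+F+\tO(k^{-5/4}),\qquad F:=R_1+R_2-\gamma U-\tfrac12L^2+\tfrac12y^2\prec1/k .
\]

It remains to show that $kF\simeq\cst$. By \eqref{Lsize} and \eqref{llna}, $kL^2\simeq B^2\kappa^2$. By \eqref{Z} and \eqref{llnb}, $\sqrt k\,y\simeq(2k^2/Z_0)\mean{\alpha^2}$, so $ky^2\simeq\cst$ as well. Next, $kR_1$ is a linear combination of
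\begin{equation}\label{four}
 \mean{\alpha^2}^2,\qquad\mean{\alpha^4},\qquad\mean{\alpha^2\beta},\qquad\mean{\beta^2},
\end{equation}
with deterministic coefficients of size $\tO(1)$. The coefficient of $\mean{\beta^2}$ is $-k^2gbn/t$.

To treat $R_2$, give $\alpha$ weight $1$, and give $\beta$ and $\mean{\alpha^2}$ weight $2$. Then $kR_2$ is a linear combination of terms $\mean{\alpha^2}^i\av(f_uf'_v)$ of total weight $4$, where $f,f'$ are monomials in $\alpha,\beta$. The coefficients are deterministic and of size $\tO(\tau^2)$. By symmetry we may assume that $f'$ has weight at most $2$, that is, $f'\in\{1,\alpha,\alpha^2,\beta\}$.

We replace $\av(f_uf'_v)=\mean{f\cdot Af'}/x$ by $\mean f\mean{f'}$. If $x>\sqrt d$, this changes $kR_2$ by $O(k^{-\delta})$ w.o.p., by \eqref{mix}. If $x\le\sqrt d$, the same holds because $\tau^2\le1/d$. Since $\mean\alpha=0$ and $\mean\beta=\mean{\alpha^2}$, the result is again a combination of the quantities \eqref{four}. The coefficient of $\mean{\beta^2}$ is now $k^2b^2$. Therefore \eqref{llnb} and \eqref{llna} give
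\[
 k(R_1+R_2)\simeq\cst+k^2\Big(b^2-\frac{gbn}t\Big)\frac{q(1-q)U}k=\cst+k\gamma U .
\]
So $kF\simeq\cst$, with a constant of size $\tO(1)$.

We have shown that $\nu_{t-1}\Pi=Ce^{F^*}\nu_t$ on $\Gamma_t$, where $C$ is deterministic, $F^*\prec1/k$, and $\sum_{\Gamma_t}|F^*|\nu_t=O(k^{-1-\delta})$. Summing over $\Gamma_t$ gives $C=1+O(k^{-1-\delta})$. Thus
\[
 \|\nu_{t-1}\Pi-\nu_t\|_1=O(k^{-1-\delta}).
\]
Now $P_0=\nu_0$, $P_t=P_{t-1}\Pi$, and $\Pi$ does not increase $\|\cdot\|_1$. Adding the errors gives $\|P_t-\nu_t\|_1=O(k^{-\delta})$. The same induction applies if the process is killed at the first graph with $Z<Z_0/2$, because each $\nu_t$ avoids such graphs w.o.p. We have reached the following description of all but the last $K$ steps.

\begin{theorem}\label{approx}
Let $n^{1/30}\le d\le(1-\varepsilon)n$. There is $\delta>0$ such that, uniformly for $t\le m-K$,
\[
 \|P_t-\mu_t\|_1=O\big((m-t)^{-\delta}\big).
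\]
With probability $1-o(1)$, the algorithm has $Z\ge Z_0/2$ at all times $t\le m-K$.
\end{theorem}

\section{The last edges}\label{last}

We still assume $n^{1/30}\le d\le(1-\varepsilon)n$, and we put $\lambda=d/n$. The number of edges of a graph $F$ is denoted by $e(F)$.

\subsection{Small induced subgraphs}

Let $G$ be uniform among the graphs with a given degree sequence whose entries lie in $\{d-1,d\}$. We show that, uniformly over sets $S$ of at most $4K$ vertices and graphs $F$ on $S$,
\begin{equation}\label{local}
 \PP\{G[S]=F\}=(1+o(1))\,\lambda^{e(F)}(1-\lambda)^{\binom{|S|}2-e(F)} .
\end{equation}
For dense graphs, much sharper results are due to McKay \cite{McK}. The following standard switching argument covers our whole range.

Fix $v$ and resample two other vertices $u,u'$ as in Section~\ref{trade}. The signs are now exactly uniform given their sum, which is $0$ or $\pm1$. Let $f_w\le d$ count the common neighbors of $w$ and $v$ outside $\{u,u'\}$. Then
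\[
 (A^3)_{uv}-(A^3)_{u'v}=\sum_D\chi_wf_w+O(d).
\]
By \eqref{subg}, this is $O(d^{7/4})$ except with probability $2e^{-\sqrt d/8}$. Also $\sum_{u'\ne v}(A^3)_{u'v}=d^3+O(d^2)$. So, except with probability $2n^3e^{-\sqrt d/8}$,
\begin{equation}\label{walks}
 (A^3)_{uv}=\lambda d^2+O(d^{7/4})\qquad\text{for all }u\ne v .
\end{equation}

Let $u,v\in S$ be nonadjacent in $F$. Given a graph with $G[S]=F+uv$, choose an oriented edge $ww'$ outside $S$ with $uw,vw'\notin G$, and replace $uv,ww'$ by $uw,vw'$. This produces a graph with the same degrees and $G[S]=F$. If \eqref{walks} holds, the number of choices is
\[
 nd-2d^2+(A^3)_{uv}+O(n+Kd)=nd(1-\lambda)^2\big(1+O(d^{-1/4})\big).
\]
For a graph with $G[S]=F$ that satisfies \eqref{walks}, the number of inverse operations is
\[
 d^2-(A^3)_{uv}+O(Kd)=d^2(1-\lambda)\big(1+O(d^{-1/4})\big).
\]
Both numbers are always at most $n^2$. Double counting gives
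\[
 \PP\{G[S]=F+uv\}=\frac{\lambda}{1-\lambda}\big(1+O(d^{-1/4})\big)\PP\{G[S]=F\}+O\big(e^{-d^{1/3}}\big).
\]
Some $F$ has probability at least $2^{-8K^2}$, and every other graph on $S$ is reached from it by at most $8K^2$ changes of one pair. By induction, all probabilities met on the way exceed $(4n)^{-8K^2}$, so the additive errors are negligible. Multiplying the ratios and normalizing proves \eqref{local}, because $K^2d^{-1/4}=o(1)$.

\subsection{Probability of success}

Take $t=m-K$. By \eqref{lawj} and the monotonicity in $|j|$,
\[
 \mu_t\{r_u\ge2,\ r_v=0\}\le2\mu_t\{r_u\ge1,\ r_v=1\}.
\]
Summing over $u\ne v$ gives $(n-2K)\,\mu_t\{\max_ur_u\ge2\}\le8K^2$. So $\mu_t$ gives mass $1-o(1)$ to the graphs in which a set $S$ of $2K$ vertices has degree $d-1$ and all other vertices have degree $d$.

On these graphs $U$ and $V$ are constant, and $T=e(G[S])+\cst$ by \eqref{rr}. By Theorem~\ref{approx}, $P_{m-K}$ is thus within $o(1)$ in total variation of the probability measure on these graphs given by
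\[
 \pi(G)\propto e^{b\,e(G[S])},\qquad b:=b_{m-K}.
\]
Recall from \eqref{bK} that $b=O(1/K)$. By \eqref{local}, the law of $G[S]$ under $\pi$, given $S$, is within $o(1)$ of a binomial random graph with edge probability
\[
 \lambda'=\frac{\lambda e^b}{1-\lambda+\lambda e^b}=\lambda+O(1/K).
\]
From here on the algorithm is the urn of Section~\ref{urn}. By Theorem~\ref{greedy}, it succeeds with probability $\theta_K(\lambda')+o(1)=\theta(\lambda)+o(1)$.

\subsection{Distribution of the output}

Let $M$ be an ordered matching with $K$ edges and vertex set $S(M)$. Let $F$ be a graph on $S(M)$ with no edge of $M$. If $F$ is the set of inadmissible pairs, the urn produces $M$ with probability $\prod_{j\le K}Z_j^{-1}$. Here $Z_j$ counts the pairs outside $F$ among the vertices of the last $j$ edges of $M$.

Let $Q_\lambda$ be the law of $F$ when the $N_K-K$ pairs outside $M$ are present independently with probability $\lambda$. Define
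\[
 \psi_M(F)=\frac{Q_{\lambda'}(F)}{Q_\lambda(F)}\cdot\frac1{\theta_K(\lambda')}\prod_{j=1}^K\frac{(1-\lambda')N_j}{Z_j}.
\]
This is a constant multiple of $e^{b\,e(F)}\prod_jZ_j^{-1}$. Hence the algorithm, started from $\pi$, outputs a $d$-regular graph $G$ with probability proportional to
\[
 X(G):=m^{-K}\sum_{M\subseteq G}\psi_M\big(G[S(M)]-M\big).
\]
We show that $\E|X-1|\to0$ when $G$ is a uniform $d$-regular graph.

The set $S(M)$ has $\prod_jN_j$ ordered perfect matchings. By symmetry, the urn with parameter $\lambda'$ produces each of them with probability $\theta_K(\lambda')/\prod_jN_j$. It follows that $\psi_MQ_\lambda$ is a probability measure: it is the law of $F$ in that urn, conditioned on the output $M$. By symmetry again, under this law $(e(F),Z_1,\dots,Z_K)$ is distributed as in the urn conditioned on success.

Jensen's inequality gives
\[
 \log\frac{Q_{\lambda'}(F)}{Q_\lambda(F)}\le b\big(e(F)-\lambda(N_K-K)\big).
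\]
Since $b$ and $\lambda'-\lambda$ are $O(1/K)$, the right side has absolute mean $O(1)$ in the urn with parameter $\lambda'$. This remains true after conditioning on success. Together with \eqref{logs}, we find that $\log^+\psi_M$ has mean $O(\log^2K)=o(\log n)$ under $\psi_MQ_\lambda$. By Markov's inequality, the truncation
\[
 \hat\psi_M:=\psi_M\mathbf 1\{\psi_M\le\sqrt n\}
\]
therefore has mean $1-o(1)$ under $Q_\lambda$.

Define $\hat X\le X$ by using $\hat\psi_M$ in place of $\psi_M$. The complete graph has $(1+o(1))(n^2/2)^K$ ordered matchings with $K$ edges, and $\lambda n^2/2=m$. So \eqref{local} gives $\E X\to1$ and $\E\hat X\to1$.

In $\E\hat X^2$, the vertex-disjoint pairs $M,M'$ contribute $1+o(1)$, by \eqref{local} with $|S|=4K$. For a given $M\subseteq G$, at most $2K^2d\,m^{K-1}=4K^2m^K/n$ ordered matchings $M'\subseteq G$ meet $S(M)$. The remaining pairs thus contribute at most $4K^2n^{-1/2}\,\E\hat X=o(1)$. Hence $\hat X\to1$ in $L^2$, and $X\to1$ in $L^1$.

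The probability of success is bounded away from zero. Replacing $\pi$ by $P_{m-K}$ therefore changes the conditional law of the output by $o(1)$. The range $d<n^{1/30}$ is covered by the theorem of Steger and Wormald quoted in Section~\ref{earlier}, since $\theta(0)=1$. This completes the proof of the main result.

\begin{theorem}\label{main}
Fix $\varepsilon>0$. The following hold as $n\to\infty$, uniformly for $1\le d\le(1-\varepsilon)n$ with $dn$ even.
\begin{enumerate}
\item The Steger--Wormald algorithm succeeds with probability $\theta(d/n)+o(1)$. The function $\theta$ is given by \eqref{theta} and is positive on $[0,1)$.
\item Conditioned on success, its output has total variation distance $o(1)$ from the uniform distribution on the $d$-regular graphs with $n$ labeled vertices.
\end{enumerate}
\end{theorem}

For $d\sim n/2$, for example, the probability of success tends to $\theta(1/2)=0.2636\ldots$.

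\section{Running time}

We count arithmetic operations and random choices at unit cost. Keep the remaining balls in an array and the edges in a hash table. One draw then takes constant expected time, and with $2k$ balls left it is accepted with probability $Z/\binom{2k}2$. Let $d\le n/2$.

If $d\ge n^{1/30}$, Theorem~\ref{approx} shows that with probability $1-o(1)$ the acceptance probability is at least $1/5$ as long as $k\ge K$. If $d<n^{1/30}$, it is at least $1/2$ as long as $k>d^2$, since each ball lies in at most $d^2$ rejected pairs. In both cases these steps use at most $6m$ draws with probability $1-o(1)$. The remaining steps, up to absorption, use an expected number of $O(K^3)$ or $O(d^6)$ draws, respectively. This is $o(m)$.

We therefore restart whenever the urn is not empty after $7m$ draws. A run that would have succeeded is interrupted with probability $o(1)$, and each run succeeds with probability at least $\theta(1/2)-o(1)$. For $d>n/2$ we generate an $(n-1-d)$-regular graph and take its complement, in time $O(n^2)=O(dn)$. This yields our last theorem.

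\begin{theorem}\label{time}
For all large $n$ and all $1\le d\le n-1$ with $dn$ even, this procedure outputs a $d$-regular graph on $n$ vertices in expected time $O(dn)$. Its total variation distance from the uniform distribution tends to zero, uniformly in $d$.
\end{theorem}

\section{Concluding remarks}

Theorem~\ref{main} concerns total variation. It does not assert that every individual graph has asymptotically the uniform probability, as the results of \cite{SW,KV} do for small $d$. The exact range of that stronger property is not determined here. We have also made no attempt to optimize the rate of convergence.

The normalization \eqref{norm} is valid for arbitrary prescribed degrees. For irregular sequences, the weights $r_ur_v$ need a correction already in the sparse case \cite{BKS}. It would be interesting to find corrected weights for dense irregular sequences for which an analogue of \eqref{system} can be solved.

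\end{document}
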